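\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[a4paper, total={6in, 8in}]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\wt}{wt}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hh}{\hat h}

\title{Points of small height on subvarieties of abelian varieties and the effective Bogomolov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

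\begin{abstract}
We prove the effective Bogomolov conjecture, up to a power of a logarithm, for every abelian variety over $\Qbar$: the essential minimum of a subvariety which is not a coset is bounded below by the inverse of its obstruction index. Galateau had obtained such a bound assuming a conjecture of Serre on ordinary primes. We also determine, with the optimal exponents in the degree, how the points of small height on an arbitrary subvariety are distributed. This is the abelian analogue of a theorem of Amoroso and Viada for tori. The proof is a $p$-adic determinant method at a single prime of good reduction, whose reduction type plays no role.
\end{abstract}

\section{Introduction}

Let $A$ be an abelian variety of dimension $g\geq 2$ over $\Qbar$, let $L$ be a symmetric ample line bundle on $A$ and let $\hh$ be the associated N\'eron--Tate height. For a closed subset $X\subseteq A$ and $\eta>0$ we write
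\[
X(\eta)=\{x\in X(\Qbar)\mid \hh(x)\leq \eta\}.
\]
If $X$ is irreducible, its \emph{essential minimum} is
\[
\mu(X)=\inf\{\eta>0\mid X(\eta)\text{ is Zariski dense in }X\}.
\]
We ask how small $\mu(X)$ can be in terms of the geometry of $X$. Passing to the cube of $L$ only affects constants, so we assume that $L$ embeds $A$ as a projectively normal subvariety of $\PP^n$ \cite[Thm.\,7.3.1]{BL}. A \emph{form of degree $m$} is an element of $H^0(A,L^m)$, and a \emph{coset} is a translate of an abelian subvariety, possibly a point.

Ullmo \cite{Ullmo} and Zhang \cite{Zhang} proved Bogomolov's conjecture that $\mu(X)>0$ unless $X$ is a coset containing a torsion point. For the remaining cosets any lower bound must involve a field of definition, and one is led to Lehmer's problem, see \cite{Mello} for recent progress. For all other $X$ there is a purely geometric bound. David and Philippon \cite{DP2} gave one which is a negative power of $\deg X$, with an exponent much larger than the expected one. A different line of work makes the bound uniform in $A$ \cite{GGK,LLY}. As far as we know, it does not give the optimal dependence on $X$.

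That dependence is predicted in terms of the obstruction index. Let $\langle X\rangle$ be the smallest coset containing $X$, and call $X$ \emph{transverse} if $\langle X\rangle=A$. If $X$ is not a coset, its \emph{obstruction index} $\omega(X)$ is the least degree of a form which vanishes on $X$ but not on $\langle X\rangle$. The effective Bogomolov conjecture, see \cite{DP07,Gal1}, asserts that
\begin{equation}\label{eq: conjecture}
\mu(X)\gg \omega(X)^{-1}
\end{equation}
for every transverse $X\neq A$, with a constant depending only on $(A,L)$. The exponent cannot be improved. Indeed, a component $X_M$ of $[M]^{-1}X$ has $\mu(X_M)=\mu(X)/M^2$ and $\omega(X_M)\leq M^2\omega(X)$.

For subvarieties of a torus, Amoroso and David \cite{AD} proved the analogue of \eqref{eq: conjecture} up to a power of $\log \omega(X)$. Galateau \cite{Gal1,Gal2} carried this over to abelian varieties under a hypothesis on the reductions of $A$, which holds when $A$ has a positive density of ordinary primes over some number field. Serre conjectured that this is always the case. It is known for products of elliptic curves, for abelian surfaces, for abelian varieties with complex multiplication and in some further cases, but to our knowledge not in general.

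Our first theorem needs no hypothesis on $A$.

\begin{theorem}\label{thm: essential minimum}
Let $X\subseteq A$ be an irreducible subvariety which is not a coset. Then
\[
\mu(X)\gg \omega(X)^{-1}\,(\log 3\omega(X))^{-2g^3}.
\]
In particular, if $X$ is transverse of codimension $c$ then
\[
\mu(X)\gg (\deg X)^{-1/c}\,(\log (3\deg X))^{-2g^3}.
\]
\end{theorem}

The constants depend only on $(A,L)$, and not on $\langle X\rangle$ or on a field of definition of $X$. We do not prove \eqref{eq: conjecture} itself: a logarithmic loss remains, as it does for tori. We have not tried to optimize its exponent.

The second theorem describes all points of small height, on a closed subset which may be reducible.

\begin{theorem}\label{thm: distribution}
There is a constant $C=C(A,L)$ with the following property. Let $X\subseteq A$ be the common zero set of forms of degree at most $\delta$, and let $\theta\geq C\delta(\log 3\delta)^{2g^3}$. Then the irreducible components $Z_1,\dots,Z_r$ of the Zariski closure of $X(1/\theta)$ are cosets, and
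\[
\sum_{i=1}^r\theta^{\dim Z_i}\deg Z_i\leq \theta^g\deg A.
\]
\end{theorem}

Thus at most $\theta^g\deg A$ points of $X$ of height at most $1/\theta$ lie outside the cosets of positive dimension contained in $X$. Pulling back by $[M]$ shows that both the height threshold and the count have the best possible exponent of $\delta$. For tori this result is due to Amoroso and Viada \cite{AV}. We do not know of an earlier version for abelian varieties, even under Serre's conjecture. For curves the same method gives a bound in terms of the degree alone.

\begin{corollary}\label{cor: curves}
Let $X\subseteq A$ be a transverse curve of degree $e$. Then there is a number $\theta\ll e^{1/(g-1)}(\log 3e)^{2g^3}$ such that $X$ has at most $e\theta$ points of height at most $1/\theta$.
\end{corollary}

As in \cite{AD,Gal1,Gal2}, we exploit the fact that many $p$-torsion points are $p$-adically close to the origin. From \cite{AV} we take the comparison of Hilbert functions, the shape of the main estimate and the outline of the deduction in Section \ref{sec: bogomolov}. The difficulty at a general prime is that the torsion points approach the origin at different rates in different directions, and that these directions vary with the place above $p$. We deal with it in three steps. The structure theorem for finite group schemes places the torsion points in a polydisc whose radii exactly account for their number. Abhyankar's inequality then shows that, along a subvariety of codimension $c$, only $c$ of the $g$ directions of this polydisc impose conditions. Finally, we use a determinant in the manner of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB} instead of an auxiliary function. This lets us treat each place separately, and no zero estimate is needed.

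\paragraph{Notation.} The constants $C_1,C_2,\dots$ and those implicit in $\ll$ and $O$ depend only on $(A,L)$. Translation by $a$ is denoted by $\tau_a$. A closed subset of $A$ is \emph{cut out in degree $m$} if it is the common zero set of forms of degree at most $m$, or equivalently of degree exactly $m$. Its degree is the sum of the degrees of its irreducible components. For a closed subset $X$, taken with its reduced structure, $H_X(m)$ is the dimension of the image of $H^0(A,L^m)$ in $H^0(X,L^m)$. By projective normality this is the Hilbert function of $X\subseteq\PP^n$. Absolute values on a number field $K'$ extend the usual ones on $\QQ$, and for a place $w$ we put $n_w=[K'_w:\QQ_w]/[K':\QQ]$.

\section{Preliminary estimates}

\paragraph{Translates and Hilbert functions.} We use B\'ezout's theorem in the following form. If $Y$ is irreducible and $F$ is a form of degree at most $m$ which does not vanish on $Y$, then the components $Y_i$ of $Y\cap\{F=0\}$ satisfy
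\begin{equation}\label{eq: bezout}
\sum_i m^{\dim Y_i}\deg Y_i\leq m^{\dim Y}\deg Y.
\end{equation}

\begin{lemma}\label{lem: basic}
Let $X\subseteq A$ be closed, let $a\in A(\Qbar)$ and let $m\geq 1$ be an integer.
\begin{enumerate}
\item[(i)] If $X$ is cut out in degree $m$, then $\deg X\leq m^g\deg A$ and $X+a$ is cut out in degree $2m$.
\item[(ii)] If $ma=0$, then $\tau_a^*L^m\cong L^m$ and hence $H_{X+a}(m)=H_X(m)$.
\item[(iii)] We have $H_X(4m)\leq 4^nH_X(m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Starting from $A$, cut every variety not contained in $X$ by an equation of $X$ which does not vanish on it, and repeat with the resulting components. This ends with subvarieties of $X$ which cover $X$, so the degree bound follows from \eqref{eq: bezout}. If the forms $F_i$ of degree $m$ cut out $X$, then $X+a$ is cut out by the products of the $\tau_{-a}^*F_i$ with the sections of the globally generated bundle $\tau_a^*L^m$. By the theorem of the square these are forms of degree $2m$. The same theorem gives (ii).

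For (iii), pass to an initial ideal. Then $H_X(j)$ counts the monomials of degree $j$ in a set of monomials in $T_0,\dots,T_n$ which is closed under division. Let each monomial $T^\alpha$ of degree $j+1$ in this set give weight $\alpha_i$ to $T^\alpha/T_i$. It gives away $j+1$ in total, while a monomial $T^\beta$ of degree $j$ receives at most $\sum_i(\beta_i+1)=j+n+1$. Hence $(j+1)H_X(j+1)\leq (j+n+1)H_X(j)$, which says that $H_X(j)/\binom{j+n}{n}$ is non-increasing. Finally, $\binom{4m+n}{n}\leq 4^n\binom{m+n}{n}$.
\end{proof}

\paragraph{Forms of small norm.} Fix a number field $K$ over which $A$, $L$, all endomorphisms of $A$ and an isomorphism $[2]^*L\cong L^4$ are defined. At each place of $K$ we give $L$ its canonical metric, for which this isomorphism is an isometry. If $K'$ is a finite extension of $K$, $y\in A(K')$ and $e$ is a non-zero element of the fibre $L_y$, then
\begin{equation}\label{eq: height}
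\hh(y)=-\sum_w n_w\log\|e\|_w,
\end{equation}
see \cite[Sec.\,9.5]{BG}.

Choose over $K$ forms $s_0,\dots,s_g$ of degree $1$ without a common zero, and a basis of $H^0(A,L^i)$ for each $1\leq i\leq g+1$. Fix a positive integer $N$, divisible by the discriminant of $K$, such that $A$ extends to an abelian scheme $\cA$ over $\cO_K[1/N]$, $L$ extends to a line bundle $\cL$ on $\cA$, and the above isomorphism and all the chosen forms extend as well. At a place not dividing $N\infty$ the canonical metric is then the one induced by $\cL$. We call a form of degree $\lambda$ \emph{integral} if it lies in $H^0(\cA,\cL^\lambda)$.

The next construction is a variant of one of Looper \cite{Looper}.

\begin{lemma}\label{lem: small forms}
For $\lambda\geq 2$, the space $H^0(A,L^\lambda)$ is spanned by integral forms whose supremum norm is at most $\lambda^{C_1}$ at every place dividing $N\infty$.
\end{lemma}
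\begin{proof}
Suppose that $\lambda>g+1$ and let $q=4^j$ be the largest power of $4$ with $(g+1)q<\lambda$. The forms $[2^j]^*s_i$ have degree $q$, have no common zero, and have the same supremum norms as the $s_i$. Their Koszul complex twisted by $L^\lambda$ is exact. Its terms are sums of ample line bundles, which have no higher cohomology on an abelian variety. It therefore stays exact on global sections, and
\[
H^0(A,L^\lambda)=\sum_{i=0}^g [2^j]^*s_i\cdot H^0(A,L^{\lambda-q}).
\]
Since $q\geq \lambda/(4g+4)$, we reach a degree at most $g+1$ after $O(\log\lambda)$ such steps. So $H^0(A,L^\lambda)$ is spanned by products of $O(\log \lambda)$ integral forms of bounded norm.
\end{proof}

\paragraph{Torsion points near the origin.} For a finite place $w$ of a number field we write $\cO_w$ for the ring of integers of the completion.

\begin{lemma}\label{lem: torsion}
Let $B\subseteq A$ be an abelian subvariety and let $p$ be a prime not dividing $N\deg B$. There is a subgroup $G\subseteq A[p]$ with $G\cap B=0$ which has the following property. Let $K'\supseteq K$ be a number field with $G\subseteq A(K')$, let $w\mid p$ be a place of $K'$, and let $G_w$ be the group of points of $G$ which reduce to zero at $w$. Then there are formal parameters $x_1,\dots,x_g$ along the zero section of $\cA_{\cO_w}$ and powers $q_1,\dots,q_g$ of $p$, exactly $g-\dim B$ of which differ from $1$, such that
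\[
\#G_w=q_1\cdots q_g\qquad\text{and}\qquad |x_i(t)|_w\leq p^{-1/q_i}\quad\text{for all }t\in G_w\text{ and all }i.
\]
\end{lemma}
\begin{proof}
Let $s=\dim B$ and let $\iota:B\to A$ be the inclusion. The polarization $\varphi_{L|B}=\hat\iota\circ\varphi_L\circ\iota$ has degree $b=(\deg B/s!)^2$, which is prime to $p$. Take $\psi:\hat B\to B$ with $\psi\circ\varphi_{L|B}=[b]$ and put $\phi=\iota\circ\psi\circ\hat\iota\circ\varphi_L$. This endomorphism of $A$ has image $B$ and acts on $B$ as $[b]$, so $\phi^2=b\phi$. We take $G=A[p]\cap\ker\phi$, which meets $B$ trivially.

Let $v$ be the place of $K$ below $w$. It is unramified, so its residue field is $\FF=\cO_v/p\cO_v$. We work over $\cO_v$, where $\phi$ extends to $\cA$. Since $b^{-1}\phi$ acts as an idempotent on $\cA[p]$, its kernel $\cG$ is a direct factor of $\cA[p]$. In particular $\cG$ is finite and flat, with generic fibre $G$. Likewise $b^{-1}d\phi$ is an idempotent of rank $s$ on the free $\cO_v$-module $\Lie\cA$. As $\Lie\cA_\FF[p]=\Lie\cA_\FF$, the space $\Lie\cG_\FF$ has dimension $r=g-s$.

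Let $\cG^0$ be the identity component of $\cG$, so that $G_w=\cG^0(\cO_w)$ and $\#G_w$ is the rank of $\cG^0$. By the structure theorem for finite connected group schemes over a perfect field \cite[Sec.\,14.4]{Waterhouse},
\[
\cO(\cG^0)/p\,\cO(\cG^0)\cong\FF[y_1,\dots,y_r]/(y_1^{q_1},\dots,y_r^{q_r})
\]
for certain powers $q_1,\dots,q_r>1$ of $p$. Put $q_i=1$ for $i>r$. Then $\#G_w=q_1\cdots q_g$.

The completion of $\cO_\cA$ along the zero section surjects onto this ring. Lift $y_1,\dots,y_r$ to elements $x_1,\dots,x_r$ of its augmentation ideal. They are independent in the cotangent space of $\cA_\FF$, so we can complete them to formal parameters $x_1,\dots,x_g$. After subtracting from $x_{r+1},\dots,x_g$ suitable polynomials in $x_1,\dots,x_r$ without constant term, we may assume that these map to zero. For every $i$ the image of $x_i^{q_i}$ in $\cO(\cG^0)$ is now divisible by $p$. Evaluating at $t\in G_w$ gives $|x_i(t)|_w^{q_i}\leq 1/p$.
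\end{proof}

\paragraph{A determinant estimate.} Let $k\supseteq K$ be a field, let $x_1,\dots,x_g$ be formal parameters of $A_k$ at the origin and let $q_1,\dots,q_g$ be positive integers. The \emph{weight} of a monomial $x^\alpha$ is $\wt(\alpha)=\sum_i\alpha_i/q_i$. We say that a form $F$ has \emph{weight at least $\kappa$} at a point $y$ if the Taylor expansion of $\tau_y^*F$ at the origin involves only monomials of weight at least $\kappa$. This does not depend on the local trivialization used, because such power series form an ideal.

\begin{lemma}\label{lem: conditions}
Let $Y\subseteq A_k$ be a geometrically integral subvariety of codimension $c$, and let $\kappa$ and $\lambda$ be positive integers. The space of forms of degree $\lambda$ which have weight at least $\kappa$ at every point of $Y(k)$ has codimension at most
\[
\kappa^c\,Q\,H_Y(2\lambda),\qquad\text{where }Q=\max_{\#I=c}\ \prod_{i\in I}q_i.
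\]
\end{lemma}
\begin{proof}
Let $\cO_{A,Y}$ be the local ring of $A_k$ at the generic point of $Y$. For $f\in\cO_{A,Y}$ we expand
\[
f(y+x)=\sum_\alpha f_\alpha(y)x^\alpha\in k(Y)[[x_1,\dots,x_g]].
\]
This is a ring homomorphism with $f_0=f|_Y$. If $f$ is regular at a point $y\in Y(\bar k)$, then so are the $f_\alpha$, and the series specializes to the Taylor expansion of $\tau_y^*f$. In particular the homomorphism is injective. Order the exponents by weight, breaking ties lexicographically, and for $f\neq 0$ let $\nu(f)$ be the least $\alpha$ with $f_\alpha\neq 0$. Then $\nu$ is a valuation.

We first show that the values of $\nu$ span a subspace $W\subseteq\QQ^g$ of dimension at most $c$. This is a case of Abhyankar's inequality \cite{Abhyankar}. Take $u_1,\dots,u_{g-c}\in\cO_{A,Y}$ whose restrictions form a transcendence basis of $k(Y)$, and suppose that $h_1,\dots,h_j\in\cO_{A,Y}$ have linearly independent values. A non-zero polynomial in the $u_i$ over $k$ has value $0$. Hence the non-zero terms of a polynomial $\sum_\beta P_\beta(u)h^\beta$ have distinct values and cannot cancel. The $u_i$ and $h_i$ are thus algebraically independent in $k(A)$, and $j\leq c$.

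There is therefore a set $I$ of $c$ coordinates such that the projection $W\to\QQ^I$ is injective. An exponent of weight less than $\kappa$ satisfies $0\leq\alpha_i<\kappa q_i$. So $\nu$ takes at most $\kappa^cQ$ values of weight less than $\kappa$.

Choose a form $s$ of degree $1$ which does not vanish on $Y$. For a form $F$ of degree $\lambda$ put $\nu(F)=\nu(F/s^\lambda)$, with $\nu(0)=\infty$. This does not depend on $s$. Given $y\in Y(k)$ we may take $s(y)\neq 0$, so if $\wt\nu(F)\geq\kappa$ then $F$ has weight at least $\kappa$ at $y$. It remains to show that for every $\alpha$ the space
\[
\{F\mid\nu(F)\geq\alpha\}/\{F\mid\nu(F)>\alpha\}
\]
has dimension at most $H_Y(2\lambda)$. This space embeds into $k(Y)$ by $F\mapsto (F/s^\lambda)_\alpha$.

Since $L$ is symmetric, the pullback of $L\boxtimes L$ under $(y,x)\mapsto(y+x,y-x)$ is $L^2\boxtimes L^2$. Using the K\"unneth formula and trivializing $L$ near $x=0$, we can write
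\[
F(y+x)s(y-x)^\lambda=\sum_\beta F_\beta(y)x^\beta,\qquad s(y+x)^\lambda s(y-x)^\lambda=\sum_\beta S_\beta(y)x^\beta,
\]
where the $F_\beta$ and $S_\beta$ are forms of degree $2\lambda$ and $S_0$ is a non-zero constant multiple of $s^{2\lambda}$. The quotient of these two series, restricted to $Y$, is the expansion of $F/s^\lambda$. If $\nu(F)\geq\alpha$ it follows that $(F/s^\lambda)_\alpha=(F_\alpha/S_0)|_Y$. These functions lie in a space of dimension $H_Y(2\lambda)$.
\end{proof}

For forms $F_1,\dots,F_R$ of degree $\lambda$ and points $y_1,\dots,y_R$, we view $\det(F_i(y_j))$ as an element of the line $\bigotimes_jL^\lambda_{y_j}$, with the induced metrics.

\begin{proposition}\label{prop: determinant}
Let $B$, $p$ and $G$ be as in Lemma \ref{lem: torsion}, and let $Z\subseteq A$ be irreducible of codimension $c$ with $\dim Z>\dim B$. Let $\kappa$, $\lambda$ and $R$ be positive integers such that $p\mid\lambda$ and
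\[
R\geq \frac{2\kappa^c}{p}\,\#G\cdot H_Z(2\lambda).
\]
Let $F_1,\dots,F_R$ be integral forms of degree $\lambda$ and let $y_1,\dots,y_R$ be points of $Z+G$. Let $K'\supseteq K$ be a number field over which $Z$, the points of $G$ and the $y_j$ are defined. Then for every place $w\mid p$ of $K'$,
\[
\|\det(F_i(y_j))\|_w\leq p^{-\kappa R/2}.
\]
\end{proposition}
\begin{proof}
Put $k=K'_w$ and take the $x_i$ and $q_i$ from Lemma \ref{lem: torsion}. Since $g-\dim B>c$, every set of $c$ indices misses some $i$ with $q_i\geq p$. Hence $Q\leq\#G_w/p$ in Lemma \ref{lem: conditions}.

Let $t_1,\dots,t_e$ represent the cosets of $G_w$ in $G$. Let $U$ be the space of forms of degree $\lambda$ over $k$ which have weight at least $\kappa$ at all $k$-points of $Z+t_1,\dots,Z+t_e$. By Lemmas \ref{lem: conditions} and \ref{lem: basic}(ii), the codimension of $U$ is at most
\[
\frac{\#G}{\#G_w}\cdot\kappa^c\,\frac{\#G_w}{p}\,H_Z(2\lambda)\leq \frac R2.
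\]
We may assume that the $F_i$ are linearly independent, so that they span a free $\cO_w$-module $M$ of rank $R$. The submodule $M\cap U$ is saturated and has rank at least $R/2$. After a change of basis in $\mathrm{GL}_R(\cO_w)$, which does not affect the norm of the determinant, at least $R/2$ of the $F_i$ lie in $U$.

Let $F\in M\cap U$, and write $y_j=z+t$ with $t\in G_w$ and $z$ a $k$-point of some $Z+t_l$. The point $z$ extends to a section of $\cA_{\cO_w}$. Trivializing $\tau_z^*\cL^\lambda$ near the zero section, we expand $\tau_z^*F=\sum_\alpha a_\alpha x^\alpha$ with $a_\alpha\in\cO_w$. Here $a_\alpha=0$ whenever $\wt(\alpha)<\kappa$, while $|x(t)^\alpha|_w\leq p^{-\wt(\alpha)}$. Therefore
\[
\|F(y_j)\|_w=\Big|\sum_\alpha a_\alpha x(t)^\alpha\Big|_w\leq p^{-\kappa}.
\]
So at least $R/2$ rows of the matrix have entries of norm at most $p^{-\kappa}$, and all other entries have norm at most $1$.
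\end{proof}

\section{Points of small height on a component}

\paragraph{The main estimate.} Throughout this section, $Z$ is an irreducible component of a closed subset of $A$ which is cut out in degree $\delta$, and $Z$ is not a coset. Its codimension $c$ then satisfies $1\leq c\leq g-1$. We will need to tell the translates of $Z$ apart by forms of low degree. The proof of the following lemma is postponed to the end of the section.

\begin{lemma}\label{lem: separation}
There is an algebraic subgroup $\Gamma\subseteq A$ with $\dim\Gamma<\dim Z$ and $\deg\Gamma\leq(2\delta)^g\deg A$ such that, whenever $a-a'\notin\Gamma$, some form of degree $2\delta$ vanishes on $Z+a'$ but not on $Z+a$.
\end{lemma}

\begin{theorem}\label{thm: main estimate}
There are an integer $\lambda\ll\delta(\log3\delta)^{2g^2}$ and a form of degree $\lambda$ which vanishes on $Z(1/\lambda)$ but not on $Z$.
\end{theorem}
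\begin{proof}
Let $\Gamma$ be as in Lemma \ref{lem: separation} and let $B$ be its identity component, so that $\deg\Gamma=[\Gamma:B]\deg B$. Put
\[
\kappa=\lceil C_2\log3\delta\rceil,\qquad P=2\cdot4^n\kappa^{g-1},
\]
with $C_2$ sufficiently large. By the prime number theorem, the product of the primes in $(P,2P]$ is at least $e^{P/2}>N(2\delta)^g\deg A$. So one of these primes, say $p$, does not divide $N\deg\Gamma$. Let $G$ be the group attached to $B$ and $p$ by Lemma \ref{lem: torsion}. Since $p\nmid[\Gamma:B]$, we have $G\cap\Gamma=G\cap B=0$. Put
\[
m=2\delta p^{2g},\qquad\lambda=2m.
\]
Then $\lambda\ll\delta(\log3\delta)^{2g^2}$.

We first bound $R=H_{Z+G}(\lambda)$ from below. Let $t\in G$. Multiplying $\#G-1<p^{2g}$ forms given by Lemma \ref{lem: separation} and a power of a linear form, we obtain a form $u_t$ of degree $m$ which vanishes on $Z+t'$ for all $t'\in G\setminus\{t\}$, but not on $Z+t$. The restrictions to $Z+G$ of the spaces $u_tH^0(A,L^m)$ are in direct sum. As $Z+t$ is irreducible, each has dimension $H_{Z+t}(m)=H_Z(m)$. By Lemma \ref{lem: basic}(iii) and the choice of $p$,
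\begin{equation}\label{eq: rank}
R\geq\#G\cdot H_Z(m)\geq4^{-n}\,\#G\cdot H_Z(2\lambda)\geq\frac{2\kappa^c}{p}\,\#G\cdot H_Z(2\lambda).
\end{equation}

Now put $S=Z(1/\lambda)$ and suppose that every form of degree $\lambda$ which vanishes on $S$ vanishes on $Z$. By Lemma \ref{lem: basic}(ii) the same holds for $S+t$ and $Z+t$, for every $t\in G$. So evaluation at the points of $S+G$ has rank $R$ on $H^0(A,L^\lambda)$. We can therefore find points $y_1,\dots,y_R\in S+G$ and forms $F_1,\dots,F_R$ as in Lemma \ref{lem: small forms} such that
\[
\Delta=\det(F_i(y_j))\neq0.
\]
Choose a number field $K'$ as in Proposition \ref{prop: determinant}. Translation by torsion points preserves $\hh$, so \eqref{eq: height} gives
\[
-\sum_wn_w\log\|\Delta\|_w=\lambda\sum_j\hh(y_j)\leq R.
\]

We estimate the left-hand side place by place. If $w\mid N\infty$ then $\|\Delta\|_w\leq R!\,\lambda^{C_1R}$. Since $R\leq\lambda^g\deg A$, we have
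\[
\sum_{w\mid N\infty}n_w\log\|\Delta\|_w\leq C_3R\log\lambda,
\]
where $C_3$ does not depend on $C_2$. If $w\mid p$ then $\|\Delta\|_w\leq p^{-\kappa R/2}$, by \eqref{eq: rank} and Proposition \ref{prop: determinant}. At all other places $\|\Delta\|_w\leq1$. Using $\sum_{w\mid p}n_w=1$ and dividing by $R$, we find
\[
\tfrac12\kappa\log p\leq1+C_3\log\lambda=1+C_3\log4\delta+2gC_3\log p.
\]
The left-hand side is at least $\kappa/4+(\kappa/4)\log p$, so this is false when $C_2$ is large enough.
\end{proof}

\paragraph{Separating translates.} A translate of $Z$ may well lie in the closed set of which $Z$ is a component. The following argument, which is close to one in \cite{AV}, shows that other translates of that set can then be used instead.

\begin{proof}[Proof of Lemma \ref{lem: separation}]
Let $W$ be cut out in degree $\delta$ and have $Z$ as a component. Define
\[
T=\{u\in A\mid Z+u\subseteq W\},\qquad\Gamma=\{a\in A\mid a+T\subseteq T\}.
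\]
The set $T$ is closed and contains $0$, so $\Gamma\subseteq T$. For $a\in\Gamma$ the descending chain of closed sets $ja+T$ is eventually constant, whence $a+T=T$. Thus $\Gamma$ is a group. Moreover
\[
\Gamma=\bigcap_{z\in Z,\ u\in T}(W-z-u),
\]
so by Lemma \ref{lem: basic}(i) it is cut out in degree $2\delta$ and has degree at most $(2\delta)^g\deg A$.

If $B$ is the identity component of $\Gamma$, then $Z+B$ is irreducible and $Z\subseteq Z+B\subseteq W$. Hence $Z+B=Z$. Since $Z$ is not a coset, $\dim B<\dim Z$.

Finally, let $a-a'\notin\Gamma$. There is then a $u\in T$ with $Z+a-a'+u\not\subseteq W$. The set $W-u+a'$ contains $Z+a'$ but not $Z+a$, and it is cut out in degree $2\delta$.
\end{proof}

\section{The effective Bogomolov conjecture}\label{sec: bogomolov}

\paragraph{From components to arbitrary subvarieties.} A subvariety with small obstruction index need not be a component of any set cut out in low degree. We therefore apply Theorem \ref{thm: main estimate} to a suitable larger variety.

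\begin{proposition}\label{prop: alternative}
There is a constant $C=C(A,L)\geq 1$ with the following property. Let $W\neq A$ be cut out in degree $\delta$, let $Y\subseteq W$ be an irreducible subvariety and let $\theta\geq C\delta(\log3\delta)^{2g^3}$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] there is a coset $Z$ with $Y\subseteq Z\subseteq W$;
\item[(b)] there is a form of degree at most $\theta$ which vanishes on $Y(1/\theta)$ but not on $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $C_4\geq1$ be an admissible implicit constant in Theorem \ref{thm: main estimate}, and define
\[
\delta_0=\delta,\qquad\delta_{j+1}=\lceil C_4\delta_j(\log3\delta_j)^{2g^2}\rceil.
\]
For $j\leq g$ we have $\log3\delta_j\ll\log3\delta$. We can therefore choose $C$ so that $\delta_g\leq\theta$.

Let $W_j$ be the common zero set of all forms of degree at most $\delta_j$ which vanish on $Y$. Then
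\[
Y\subseteq W_g\subseteq\dots\subseteq W_0\subseteq W.
\]
Choose a component $Z_g$ of $W_g$ containing $Y$, and for $j=g-1,\dots,0$ a component $Z_j$ of $W_j$ containing $Z_{j+1}$. These $g+1$ nested irreducible varieties have dimension at most $g-1$. Hence $Z_j=Z_{j+1}$ for some $j<g$, and we call this variety $Z$.

If $Z$ is a coset then (a) holds. Otherwise, apply Theorem \ref{thm: main estimate} to $Z$ as a component of $W_j$. We obtain a form $F$ of degree $\lambda\leq\delta_{j+1}\leq\theta$ which vanishes on $Z(1/\lambda)\supseteq Y(1/\theta)$ but not on $Z$. If $F$ vanished on $Y$, it would vanish on $W_{j+1}\supseteq Z$. So it does not vanish on $Y$, and (b) holds.
\end{proof}

\paragraph{The essential minimum.} We recall Chardin's bound \cite{Chardin}: an irreducible projective variety $X$ of dimension $d$ satisfies $H_X(m)\leq\binom{m+d}{d}\deg X$ for all $m\geq1$. On the other hand $H_A(m)=m^g\deg A/g!$. Comparing the two shows that a transverse $X$ of codimension $c\geq 1$ has
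\begin{equation}\label{eq: omega}
\omega(X)\ll(\deg X)^{1/c}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: essential minimum} and Corollary \ref{cor: curves}]
Let $W$ be the zero set of a form of degree $\delta=\omega(X)$ which vanishes on $X$ but not on $\langle X\rangle$. Apply Proposition \ref{prop: alternative} with $Y=X$ and $\theta=C\delta(\log3\delta)^{2g^3}$. Every coset containing $X$ contains $\langle X\rangle$, so (a) is impossible. By (b), the set $X(1/\theta)$ is not dense in $X$, and $\mu(X)\geq1/\theta$. The bound in terms of $\deg X$ follows from \eqref{eq: omega}.

If $X$ is a transverse curve of degree $e$, then (b) and B\'ezout's theorem give $\#X(1/\theta)\leq e\theta$, and \eqref{eq: omega} bounds $\theta$ as required.
\end{proof}

\paragraph{The distribution of small points.} It remains to treat an arbitrary closed subset.

\begin{proof}[Proof of Theorem \ref{thm: distribution}]
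If $X=A$, the claim follows from the density of the torsion points. So let $X\neq A$, take $C$ from Proposition \ref{prop: alternative} and put $S=X(1/\theta)$. Consider the finite collections $\mathcal C$ of irreducible subvarieties of $A$ which cover $S$ and satisfy
\[
\sum_{Y\in\mathcal C}\theta^{\dim Y}\deg Y\leq\theta^g\deg A.
\]
One of them is $\{A\}$. Choose one for which the numbers of members of dimension $g,g-1,\dots,0$ form a lexicographically minimal vector.

Let $Y\in\mathcal C$. By minimality, $Y$ meets $S$ and is not contained in another member. Moreover, every form of degree at most $\theta$ which vanishes on $Y\cap S$ vanishes on $Y$. Otherwise \eqref{eq: bezout} would allow us to replace $Y$ by the components of its intersection with the zero set of that form. Applied to the equations of $X$, this shows that $Y\subseteq X$, and so $Y\cap S=Y(1/\theta)$. It also rules out alternative (b) of Proposition \ref{prop: alternative} with $W=X$. Hence there is a coset $Z$ with $Y\subseteq Z\subseteq X$.

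Take $y\in Y\cap S$ and write $Z=y+B$ with $B$ an abelian subvariety. The translates of $y$ by the torsion points of $B$ belong to $S$ and are dense in $Z$. So $Z$ lies in the closure of $S$, and therefore in some member $Y'$ of $\mathcal C$. Then $Y\subseteq Y'$, which forces $Y=Z=Y'$.

Thus the members of $\mathcal C$ are cosets which lie in the closure of $S$ and cover it, and none contains another. They are exactly its irreducible components.
\end{proof}

\end{document}
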